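\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\s}{\sigma}
\newcommand{\X}{\mathcal{X}}

\title{The Mizohata--Takeuchi inequality for semialgebraic weights in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the largest possible loss in the local Mizohata--Takeuchi inequality for $k$-dimensional submanifolds of Euclidean space, when the weight is semialgebraic of bounded complexity. On a ball of radius $R$ the loss is at most $R^{(k-1)/3+\e}$, and the exponent $(k-1)/3$ is attained by the cubic Veronese manifold. In particular, for such weights the local conjecture holds for all smooth curves in every dimension, and fails for surfaces.
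\end{abstract}

\subsection*{Introduction}
The subject of this paper is the inequality
\[\int\abs{Ef}^2w\le C\,\X(w)\,\norm{f}_2^2,\tag{$\ast$}\]
where $E$ is the Fourier extension operator of a $k$-dimensional submanifold of $\R^d$, and $\X(w)$ is the supremum of the integrals of the weight $w$ over translates of its normal spaces. For hypersurfaces it originates in work of Takeuchi \cite{Takeuchi} and Mizohata \cite{Mizohata}; for arbitrary codimension see Bennett, Nakamura and Shiraki \cite{BNS}. In the local form of the conjecture, $w$ is supported in a ball of radius $R$ and a factor $R^\e$ is allowed.

For general weights the conjecture is false. Cairo \cite{Cairo} found a logarithmic loss. Power losses were then found by Cairo and Zhang \cite{CZ} and, on smooth hypersurfaces, by Cairo, Gottlieb Fenves, Kova\v{c}, Oliveira, Zakharov and Zhang \cite{CGKOZZ}. Upper bounds with a power loss are due to Carbery, Iliopoulou and Wang \cite{CIW} for hypersurfaces, and to Carbery, Li, Pang and Yung \cite{CLPY} for the moment curve.

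The weights in these counterexamples become more complicated as $R$ grows, and for simple weights there are positive results. On the sphere, ($\ast$) holds for radial weights \cite{BRV} \cite{CS}. Hao, Wang and Zhang \cite{HWZ} recently proved it for uniformly convex $C^2$ curves in the plane, when $w$ is the characteristic function of a semialgebraic set of bounded complexity. This raises the question whether bounded complexity is enough for other submanifolds. For the local conjecture we show that it is enough for all curves, that it is not enough in any dimension $k\ge2$, and we find the exact exponent of the worst failure.

The paper is arranged as follows.

The first section recalls what we need about semialgebraic sets. The second concerns functions $ae^{i\phi}$ with $a$ and $\phi$ semialgebraic, which we call chirps. Integrating one variable at a time, we show that short sums of chirps are approximately preserved by $E$ and its adjoint. It follows that the norm of $E$ on a semialgebraic set is almost attained on chirps.

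The main result of the third section is theorem \ref{theorem_main}: if $0\le w\le1$ is semialgebraic of bounded complexity and is supported in the ball of radius $R$, then
\[\int\abs{Ef}^2w\lesssim R^{(k-1)/3+\e}\bigl(\X(w)+R^{-N}\bigr)\norm{f}_2^2.\]
No curvature is assumed. The exponent comes from lemma \ref{lemma_scalar}, which bounds the square of an oscillatory integral by means of the sublevel sets of the gradient of its phase.

In the fourth section we prove that $(k-1)/3$ cannot be lowered for any $k$ (theorem \ref{theorem_sharp}). The example has $f=1$ and involves no arithmetic. It rests on the fact that the Airy integral $\int e^{i(y^3/3+y)}\,dy$ is non-zero although its phase has no real critical point.

The last section describes two things which we do not settle: the best exponent in a given small codimension, and the removal of the factor $R^\e$.

\subsection*{Notation}
Fix $1\le k<d$ and put $Q=[0,1]^k$. Let $\g$ be a smooth immersion of a neighbourhood of $Q$ into $\R^d$, and set
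\[Ef(x)=\int_Qe^{ix\cdot\g(s)}f(s)\,ds.\]
The normal space at $s$ is $N_s=\ker D\g(s)^T$. For a Borel function $w\ge0$ we put
\[\X(w)=\sup_{s\in Q,\ x\in\R^d}\int_{x+N_s}w,\]
and for a set $U$ we write $\X(U)=\X(1_U)$. The ball of radius $r$ about $z$ is $B(z,r)$, and $B_R=B(0,R)$.

A semialgebraic set has \emph{complexity} at most $D$ if it is a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. The complexity of a function is that of its graph. Throughout, $R$ is a large parameter, and a set or function is called \emph{tame} if it is semialgebraic of complexity bounded independently of $R$. Implied constants may depend on $\g$, on these bounds, and on auxiliary parameters such as $\e,\delta,M,N$. They never depend on $R$ or on the coefficients of the defining polynomials. We always take $0<\e<1/10$.

\section{Semialgebraic sets}

We use the following standard facts.
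\begin{enumerate}
\item[(i)] A set or function defined from tame ones by a fixed first order formula is tame; this covers derivatives and one-sided limits. A tame set is a union of $O(1)$ tame cylindrical cells. Given $M$, we may arrange that the functions bounding the open cells are $C^M$, and that a given tame function is $C^M$ on each open cell. The boundary of a tame subset of $\R^m$ has dimension less than $m$. See \cite{BCR}.
\item[(ii)] Given $J$ tame subsets of $\R^m$, there is a partition of $\R^m$ into $O(J^C)$ tame pieces, each of which is contained in or disjoint from each of the given sets. The exponent $C$ depends only on $m$, and the complexity of the pieces does not depend on $J$. See \cite{CEGS}.
\item[(iii)] If a tame subset of a fixed ball in $\R^m$ has dimension less than $m$, then for $t\le1$ its $t$-neighbourhood has measure $O(t)$. See \cite{Wongkew}.
\end{enumerate}
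If $h$ is a real tame function on a subset of $\R$ and $\abs{h}\le A$, then
\begin{equation}\label{eq_monotone}
\abs{\{\abs{h'}>B\}}\lesssim A/B,
\end{equation}
because, apart from finitely many points, this set consists of $O(1)$ intervals on which $h$ is monotone.

\begin{definition}
A \emph{chart} is a tame diffeomorphism $\theta$ from an open set $\Omega\subseteq(0,1)^m$ onto an open subset of $\R^m$, such that $\abs{\Omega}\ge2^{-m}$ and the Jacobian of $\theta$ is a positive constant $J_\theta$.
\end{definition}

Note that $J_\theta\le2^m\abs{\theta(\Omega)}$.

\begin{lemma}\label{lemma_charts}
Let $F\subseteq[-R,R]^m$ be tame and let $N>0$. Apart from a set of measure $O(R^{-N})$, $F$ is the disjoint union of the images of $O((\log R)^m)$ charts.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. We may assume that $F$ is an open cell $\{(y,t):y\in F',\ p(y)<t<q(y)\}$. Discard the part on which $q-p\le R^{-N-m}$, and divide the rest of $F'$ into $O(\log R)$ tame sets on which $\ell<q-p\le2\ell$ for a constant $\ell$. Apply the inductive hypothesis to each of these, with $N+2$ in place of $N$. If $\theta'$ is one of the resulting charts, set
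\[\theta(z,u)=\bigl(\theta'(z),\,p(\theta'(z))+2\ell u\bigr),\qquad0<u<\frac{(q-p)(\theta'(z))}{2\ell}.\]
This is a chart with Jacobian $2\ell J_{\theta'}$.
\end{proof}

Near most points, a bounded tame function is smooth with explicit bounds:

\begin{lemma}\label{lemma_regular}
Let $h$ be a real tame function on $\Omega\subseteq(0,1)^m$ with $\abs{h}\le A$. Let $0<\s<1$ and $M\ge1$. There is a tame set $Z$ of measure $O(\s)$ such that, for every $z\in\Omega\setminus Z$, the ball $B(z,\s)$ lies in $\Omega$, and on this ball $h$ is $C^M$ with
\[\abs{\partial^\nu h}\le A\s^{-\abs{\nu}}\qquad(\abs{\nu}\le M).\]
\end{lemma}
\begin{proof}
Let $G$ be the set of interior points of $\Omega$ near which $h$ is $C^M$ and at which these inequalities hold. Suppose that an inequality fails at some point, and take $\nu$ of least order for which it does. Applying (\ref{eq_monotone}) along coordinate lines to a derivative of order $\abs{\nu}-1$ shows that such points form a set of measure $O(\s)$. Hence $\abs{\Omega\setminus G}\lesssim\s$. Let $Z$ be the union of $\Omega\setminus G$ with the $\s$-neighbourhood of the boundary of $G$, and use (iii).
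\end{proof}

We call $Z$ the \emph{exceptional set} of $h$.

\section{Integration of chirps}

In this section we reduce the estimation of $E$ on a tame set to a restricted class of test functions.

\begin{definition}
A \emph{chirp of order} $A\ge0$ on $\R^m$ is a function $ae^{i\phi}$, where $a$ is a complex tame function supported in $[-R,R]^m$, $\phi$ is a real tame function, and
\[\abs{a}\lesssim R^A,\qquad\abs{\phi}\lesssim R.\]
A \emph{chirp} is a chirp whose order is bounded independently of $R$.
\end{definition}

The first lemma is an elementary, approximate analogue of the stability of oscillatory subanalytic functions under integration, proved by Cluckers, Comte, Miller, Rolin and Servi \cite{CCMRS}. For another use of bounded complexity in oscillatory integrals, see \cite{BGZZ}.

\begin{lemma}\label{lemma_integration}
Let $ae^{i\phi}$ be a chirp of order $A$ in the variables $(y,u)\in\R^m\times\R$, and let $\delta,N>0$. Then $\int ae^{i\phi}\,du$ is the sum of $O(R^\delta)$ chirps in $y$ of order $A+1$, and of a function supported in $[-R,R]^m$ which is uniformly $O(R^{-N})$.
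\end{lemma}
\begin{proof}
We may assume that $a$ is real. Let $M$ be large; all derivatives below are in $u$. Discard the points near which $a$ or $\phi$ is not $C^{M+1}$ in $u$. Discard also those at which the $j^{\rm th}$ derivative of one of them exceeds $R^{A+2+j(N+A)}$ in absolute value, for some $j\le M+1$. By (\ref{eq_monotone}), this changes the integral by $O(R^{-N})$.

Divide the rest of $[-R,R]^{m+1}$ into $(\log R)^{O(1)}$ tame sets on which each derivative of $a$ and $\phi$ of order $1,\dots,M+1$ either is at most $R^{-M-1}$ in absolute value, or has constant sign and varies by a factor at most $2$. By (i) it is enough to treat a part of one of these sets whose fibre over $y$ is an open interval. Let $\ell=\ell(y)\le2R$ be its length, and let $\mu=\mu(y)$ be the value of $\ell\abs{\phi'}$ at its midpoint. The mean value theorem and induction on $j$ give, on the whole interval,
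\[\abs{a^{(j)}}\lesssim R^A\ell^{-j},\qquad\abs{\phi^{(j)}}\lesssim(1+\mu)\ell^{-j}\qquad(1\le j\le M+1).\]
Put $L=R^{\delta/3}$. The following two cases define tame sets of $y$.

{\bf case: $\mu\ge L$.} Here $\abs{\phi'}$ is comparable to $\mu/\ell$ on the interval. Integrate by parts $M$ times. The boundary terms are chirps of order $A+1$, and the remaining integral is $O(R^{A+1}L^{-M})$.

{\bf case: $\mu<L$.} Cut the interval into $\lceil L^2\rceil$ equal parts. On the part with midpoint $u_0$, replace $ae^{i(\phi-\phi(y,u_0))}$ by its Taylor polynomial of degree $M-1$ at $u_0$. The error is $O(R^AL^{-M})$, and the integral of the polynomial is a tame function of $y$. So each part contributes a chirp of order $A+1$ with phase $\phi(y,u_0(y))$.

Taking $M$ large in terms of $A$, $\delta$ and $N$ proves the lemma.
\end{proof}

A sum of chirps may be far smaller than its terms. The next lemma rearranges the sum so that this does not happen.

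\begin{lemma}\label{lemma_regrouping}
Given $m,\e,N,A$, there is a $\delta>0$ with the following property. Let $h$ be a sum of $O(R^\delta)$ chirps of order $A$, supported in a tame set $F\subseteq[-R,R]^m$. Then, up to an error of $L^2$ norm $O(R^{-N})$, $h$ is a sum of $O(R^{(4m+2)\e})$ chirps supported in $F$, each of norm at most $\norm{h}_2+O(R^{-N})$. The number $\delta$ does not depend on the complexity of the chirps.
\end{lemma}
\begin{proof}
Write $h=\sum_{j=1}^Ja_je^{i\phi_j}$ and put $\s=R^{-\e}$. We take $\delta<\e$, so that $J\le\s^{-1}$ for large $R$. Let $M$ be large.

Apply lemma \ref{lemma_charts} to $F$, with a sufficiently large exponent. Let $\theta:\Omega\to F$ be one of the charts, and regard $a_j,\phi_j$ as functions on $\Omega$. Apply lemma \ref{lemma_regular} to each $\phi_j$ and to the real and imaginary parts of each $a_j$. Outside the exceptional sets, $\abs{\nabla\phi_j}\lesssim R/\s$. Next, for all $j,l$, apply the same lemma to the components of $\nabla(\phi_j-\phi_l)$ on each of the sets
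\[\{\abs{\nabla(\phi_j-\phi_l)}\le\s^{-2}\},\qquad\{t<\abs{\nabla(\phi_j-\phi_l)}\le2t\},\]
where $t=2^i\s^{-2}\lesssim R/\s$ and $i\ge0$. In all we obtain $O(J^2\log R)$ exceptional sets, each of measure $O(\s)$.

By (ii), $\Omega$ is divided into $O((J\log R)^C)$ tame pieces, with $C=C(m)$, each of which either lies in an exceptional set or avoids all of them. Call the latter pieces \emph{good}. The image of any other piece has measure $O(\s\abs{F})$, and we repeat the construction with this image in place of $F$. After $n$ rounds there are $O((J\log R)^{(C+m)n})$ pieces in all, and each remaining bad piece has an image of measure $O(\s^nR^m)$. Choose $n$ large in terms of $m,\e,N,A$, and then $\delta$ so small that the number of pieces is $O(R^\e)$. Then the restriction of $h$ to the complement of the images of the good pieces has norm $O(R^{-N})$.

Now cut each good piece by a grid into $O(\s^{-4m})$ parts of diameter at most $\s^4$. Let $P$ be a non-empty part, take $z_0\in P$, and work on the ball $B=B(z_0,\s)$. Join $j$ to $l$ if $\abs{\nabla(\phi_j-\phi_l)}\le\s^{-2}$ on $B$. For each connected component $c$ of this graph, choose one of its phases $\phi_c$ and set
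\[b_c=\sum_{j\in c}a_je^{i(\phi_j-\phi_c)}.\]
Thus $h\circ\theta=\sum_cb_ce^{i\phi_c}$ on $B$. Following a path of length at most $J$ in the graph, we find
\[\abs{\partial^\nu b_c}\lesssim R^{A+1}\s^{-3\abs{\nu}}\qquad(\abs{\nu}\le M).\]
So on $P$ the function $b_c$ differs by $O(R^{A+1}\s^M)$ from its Taylor polynomial $p_c$ of degree $M-1$ at $z_0$.

Let $0\le\chi\le1$ be a bump function adapted to $B$ and equal to $1$ on $P$. If $j$ and $l$ lie in different components, then for some $t\ge\s^{-2}$ the gradient of $\phi_j-\phi_l$ exceeds $t$ on $B$, and its derivatives of order $i$ are $O(t\s^{-i})$. Each integration by parts therefore gains a factor $\s$, and
\[\int\chi\,a_j\overline{a_l}\,e^{i(\phi_j-\phi_l)}=O(R^{2A}\s^M).\]
Consequently
\[\sum_c\int\chi\abs{b_c}^2=\int\chi\abs{h\circ\theta}^2+O(R^{2A+2}\s^M).\]
The Jacobian of $\theta$ is constant and is $O(R^m)$. Hence, for $M$ large, each chirp $(1_Pp_ce^{i\phi_c})\circ\theta^{-1}$ has norm at most $\norm{h}_2+O(R^{-N})$. There are $O(R^\e\s^{-4m}J)$ of these chirps, and their sum is the required approximation to $h$.
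\end{proof}

We combine the two lemmas with the power method for finding the norm of an operator:

\begin{proposition}\label{prop_testing}
Let $U\subseteq B_R$ be tame, let $Q'\subseteq Q$ be a cube, and let $\tilde\g:Q'\to\R^d$ be a polynomial map of bounded degree with $\abs{\tilde\g}\lesssim1$. Let $T:L^2(Q')\to L^2(U)$ be the operator with kernel $e^{ix\cdot\tilde\g(s)}$, and suppose that $\norm{T}\ge R^{-N}$. Then for every $\eta>0$ there are chirps $f\in L^2(Q')$ and $g\in L^2(U)$ of norm $1$ such that
\[\abs{\langle Tf,g\rangle}\gtrsim R^{-\eta}\norm{T}.\]
\end{proposition}
\begin{proof}
Let $e_s(x)=e^{ix\cdot\tilde\g(s)}1_U(x)$. The Hilbert--Schmidt norm of $(TT^*)^nT$ is at least $\norm{T}^{2n+1}$, so there is an $s$ with $\norm{(TT^*)^ne_s}_2\ge\norm{T}^{2n+1}$. Set $h_0=e_s$, $h_1=T^*h_0$, $h_2=Th_1$, and so on up to $h_{2n}$. Then $\norm{h_i}_2\ge\norm{T}^{i+1}$ for all $i$, while $\norm{h_0}_2\lesssim R^{d/2}$. If $n$ is large in terms of $\eta$, $N$ and $d$, there is therefore an $i<2n$ such that
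\[\norm{h_{i+1}}_2\gtrsim R^{-\eta/2}\norm{T}\,\norm{h_i}_2.\]
Let $u$ be whichever of $h_i,h_{i+1}$ lies in $L^2(Q')$, and let $v$ be the other. Then
\[\abs{\langle Tu,v\rangle}=\norm{h_{i+1}}_2^2\gtrsim R^{-\eta/2}\norm{T}\,\norm{u}_2\norm{v}_2,\]
and the norms of $u$ and $v$ lie between fixed powers of $R$.

Each of $u,v$ is obtained from a chirp of order $0$ by at most $2nd$ integrations in one variable. By lemma \ref{lemma_integration}, for any $\delta,N'>0$, each is a sum of $O(R^\delta)$ chirps of order $2nd$, with an error $O(R^{-N'})$. We may restrict these chirps to $Q'$ or to $U$. Apply lemma \ref{lemma_regrouping}, with $N'$ large and $\e$ small. Up to errors which do not affect the last inequality, it writes $u$ and $v$ as sums of $O(R^{\eta/4})$ chirps, of norms $O(\norm{u}_2)$ and $O(\norm{v}_2)$ respectively. Some pair $u',v'$ of these satisfies
\[\abs{\langle Tu',v'\rangle}\gtrsim R^{-\eta}\norm{T}\,\norm{u}_2\norm{v}_2.\]
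In particular, the norms of $u'$ and $v'$ are bounded below by a fixed power of $R$, so that they remain chirps after normalisation.
\end{proof}

\section{The weighted inequality}

We shall now prove the upper bound:

\begin{theorem}\label{theorem_main}
For all $D,N,\e>0$ there is a constant $C=C(\g,D,N,\e)$ with the following property. If $R\ge1$ and $w:\R^d\to[0,1]$ is a semialgebraic function of complexity at most $D$ supported in $B_R$, then for all $f\in L^2(Q)$
\[\int\abs{Ef}^2w\le CR^{(k-1)/3+\e}\bigl(\X(w)+R^{-N}\bigr)\norm{f}_2^2.\]
\end{theorem}

The proof needs two lemmas and a proposition. The first lemma concerns a single oscillatory integral. We localise to the scale on which the phase is quadratic, by a decomposition of the kind used in \cite{Fefferman}, and then apply Weyl differencing.

\begin{lemma}\label{lemma_scalar}
Let $\Phi$ be a real polynomial of bounded degree on $\R^m$, whose derivatives of order at least $3$ are $O(R)$ on $B_2$. Let $b$ be supported in $B_1$, with derivatives $O(1)$ up to an order $M$ which is sufficiently large in terms of $\e$ and $N$. Then
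\[\Bigl|\int e^{i\Phi}b\Bigr|^2\lesssim R^{3\e}\sup_{1\le r\le R^{1/3+2\e}}\frac{\abs{\{z\in B_2:\abs{\nabla\Phi(z)}\le r\}}}{r}+R^{-N}.\]
\end{lemma}
\begin{proof}
Set
\[\rho(z)=1+\sum_{\abs{\nu}\ge3}\abs{\partial^\nu\Phi(z)}^{1/\abs{\nu}},\]
so that $\rho\lesssim R^{1/3}$ on $B_2$. Consider the polynomial $y\mapsto\Phi(z+y/\rho(z))$ modulo polynomials of degree at most $2$. Its norm is $O(1)$, and is comparable to $1$ if $\rho(z)\ge2$. Bounded translations act on this finite dimensional quotient space by bounded operators with bounded inverses. It follows that $\rho$ is comparable to $\rho(z)$ on $B(z,1/\rho(z))$.

So we may cover $B_1$ by boundedly overlapping balls $B^j=B(z_j,1/\rho_j)$, where $z_j\in B_1$ and $\rho_j=\rho(z_j)$, and take a partition of unity adapted to them. Let $I_j$ be the corresponding parts of the integral.

In $I_j$ substitute $z=z_j+y/\rho_j$. The phase becomes a polynomial $q(y)$ of degree at most $2$, plus a function with bounded derivatives which we absorb into the amplitude. Call the new amplitude $\beta$. Since $q(y+u/2)-q(y-u/2)=u\cdot\nabla q(y)$, integration by parts in $u$ gives
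\begin{align*}
\Bigl|\int e^{iq}\beta\Bigr|^2&=\iint e^{iu\cdot\nabla q(y)}\beta(y+u/2)\overline{\beta(y-u/2)}\,du\,dy\\
&\lesssim\int_{B_1}(1+\abs{\nabla q(y)})^{-M}\,dy.
\end{align*}
Put $L=R^\e$ and $S_j=\{z\in B^j:\abs{\nabla\Phi(z)}\le L\rho_j\}$. As $\nabla q=\rho_j^{-1}\nabla\Phi+O(1)$, we obtain
\begin{equation}\label{eq_local}
\abs{I_j}\lesssim\abs{B^j}^{1/2}\abs{S_j}^{1/2}+L^{-M/2}\abs{B^j}.
\end{equation}

Fix a power of two $t$ with $1\le t\lesssim R^{1/3}$, and consider those $j$ for which $t\le\rho_j<2t$ and $S_j$ is non-empty. We claim that
\begin{equation}\label{eq_thin}
\sum_j\abs{B^j}\lesssim L/t.
\end{equation}
This is trivial unless $t/L$ is large. For a suitable constant $c>0$, all these $S_j$ lie in the tame set
\[S=\{z\in B_2:\rho(z)\ge ct,\ \abs{\nabla\Phi(z)}\le2Lt\}.\]
Suppose that $S$ contains a ball of radius $KL/t$, with $K\ge1$. At its centre, Markov's inequality gives
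\[\abs{\partial^\nu\Phi}\lesssim Lt\,(KL/t)^{1-\abs{\nu}}\le K^{-2}t^{\abs{\nu}}\qquad(\abs{\nu}\ge3),\]
which contradicts $\rho\ge ct$ if $K$ is a large constant. Therefore $S$, and with it each of the balls $B^j$, lies within $O(L/t)$ of the boundary of $S$. The claim now follows from (iii).

By (\ref{eq_thin}) and the Cauchy--Schwarz inequality, the first terms of (\ref{eq_local}) for these $j$ have sum
\[\lesssim(L/t)^{1/2}\,\abs{\{z\in B_2:\abs{\nabla\Phi(z)}\le2Lt\}}^{1/2}.\]
Put $r=2Lt$ and sum over the $O(\log R)$ values of $t$. The second terms of (\ref{eq_local}) contribute $O(L^{-M/2})$ in all.
\end{proof}

To apply this lemma we must cut a chirp into smooth pieces. For the rest of the section $\s=R^{-\e}$, and $M$ is sufficiently large in terms of $\e$, $N$ and $d$.

\begin{definition}
A \emph{packet} in a set $F\subseteq\R^m$ is a function $f$ of the following form. There are a chart $\theta:\Omega\to F$ and a ball $B(z_0,\s)\subseteq\Omega$ such that $f$ vanishes outside $\theta(\Omega)$ and
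\[f\circ\theta=J_\theta^{-1/2}\,b\,e^{i\psi}.\]
Here $b$ is supported in $B(z_0,\s^2)$, $\psi$ is real, and on $B(z_0,\s)$ we have, for $\abs{\nu}\le M$,
\[\abs{\partial^\nu b}\lesssim\s^{-2\abs{\nu}},\qquad\abs{\partial^\nu\psi}\lesssim R\s^{-\abs{\nu}},\qquad\abs{\partial^\nu\theta}\lesssim\s^{-\abs{\nu}}\sup_\Omega\abs{\theta}.\]
\end{definition}

\begin{lemma}\label{lemma_packets}
A chirp of norm $1$ which vanishes outside $F\subseteq\R^m$ is the sum of $O(\s^{-2m-1})$ packets in $F$ and a function of norm $O(\s^{1/3})$.
\end{lemma}
\begin{proof}
Let the chirp be $ae^{i\phi}$. Its restriction to $\{\abs{a}\le R^{-m}\}$ is an acceptable error. Divide the rest into $O(\log R)$ sets $\{t<\abs{a}\le2t\}$. Such a set has measure at most $t^{-2}$. Apply lemma \ref{lemma_charts} to it, with an exponent so large that the uncovered part is also an acceptable error. Each resulting chart $\theta:\Omega\to F$ has $J_\theta\lesssim t^{-2}$.

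Let $Z$ be the union of the exceptional sets of the real components of $\theta$, $a\circ\theta$ and $\phi\circ\theta$. Take a partition of unity on $\R^m$ by non-negative bump functions, adapted to balls of diameter $\s^2/2$ with bounded overlap, and keep those whose supports meet $\Omega\setminus Z$. Multiplying the chirp by each of them gives $O(\s^{-2m})$ packets. These bump functions sum to $1$ on $\Omega\setminus Z$, so what remains in $\theta(\Omega)$ has squared norm $O(t^2J_\theta\s)=O(\s)$. The lemma follows, as there are only $O((\log R)^{m+1})$ charts.
\end{proof}

Let $Q'\subseteq Q$ be a cube of side at most $\s$, and let $\tilde\g$ be the Taylor polynomial of $\g$ of degree $M$ at its centre. On $Q'$ the derivatives of $\tilde\g$ are bounded, and
\begin{equation}\label{eq_taylor}
\abs{\g-\tilde\g}+\abs{D\g-D\tilde\g}\lesssim\s^M.
\end{equation}
Let $U\subseteq B_R$ be tame, and let $T$ be the operator of proposition \ref{prop_testing}.

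\begin{proposition}\label{prop_packets}
If $f$ is a packet in $Q'$ and $g$ is a packet in $U$, then
\[\abs{\langle Tf,g\rangle}^2\lesssim R^{(k-1)/3+(4k+1)\e}\,\X(U)+R^{-N}.\]
\end{proposition}
\begin{proof}
We use the subscript $1$ for the data of $f$, and $2$ for those of $g$. Then
\[\langle Tf,g\rangle=(J_1J_2)^{1/2}\iint e^{i\Phi(z_1,z_2)}b_1(z_1)\overline{b_2(z_2)}\,dz_1\,dz_2,\]
where $J_1J_2\lesssim R^d$ and
\[\Phi(z_1,z_2)=\theta_2(z_2)\cdot\tilde\g(\theta_1(z_1))+\psi_1(z_1)-\psi_2(z_2).\]
Write $(z_1,z_2)=z_*+2\s^2z$, where $z_*$ is the pair of centres of the packets. As a function of $z$, the amplitude is supported in $B_1$ and has bounded derivatives, while $\partial^\nu\Phi=O(R\s^{\abs{\nu}})$ on $B_2$. Replacing $\Phi$ by its Taylor polynomial of degree $M-1$ in $z$ changes $\Phi$ and its gradient by $O(R\s^M)$. So lemma \ref{lemma_scalar} applies. Returning to the original variables, we find an $r$ with $1\le r\le R^{1/3+2\e}$ such that
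\begin{equation}\label{eq_S}
\abs{\langle Tf,g\rangle}^2\lesssim R^{3\e}J_1J_2\,r^{-1}\abs{S}+R^{-N}.
\end{equation}
Here $S$ is the set of $(z_1,z_2)$, in the product of the two balls of radius $\s$, at which $\abs{\nabla_{z_1}\Phi}\le r\s^{-2}$.

Fix $z_1$, and write $s=\theta_1(z_1)$ and $x=\theta_2(z_2)\in U$. By (\ref{eq_taylor}),
\[\nabla_{z_1}\Phi=D\theta_1(z_1)^TD\g(s)^Tx+\nabla\psi_1(z_1)+O(1).\]
So if $(z_1,z_2)\in S$, then $D\g(s)^Tx$ lies in an ellipsoid in $\R^k$ which depends only on $z_1$ and has volume $O(r^k\s^{-2k}/J_1)$. The fibres of the map $x\mapsto D\g(s)^Tx$ are the translates of $N_s$. Since $\g$ is an immersion, Fubini's theorem shows that these points $x\in U$ form a set of measure $O(\X(U)r^k\s^{-2k}/J_1)$. Dividing by $J_2$ and integrating in $z_1$ gives
\[\abs{S}\lesssim\frac{\X(U)\,r^k\s^{-2k}}{J_1J_2}.\]
Substituting this in (\ref{eq_S}) proves the proposition.
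\end{proof}

\begin{proof}[Proof of theorem \ref{theorem_main}]
We may assume that $R$ is large. If $\norm{T}\ge R^{-N}$, apply proposition \ref{prop_testing} with $\eta=\e/4$, and decompose the two chirps by lemma \ref{lemma_packets}. Proposition \ref{prop_packets} gives
\[R^{-\e/4}\norm{T}\lesssim\s^{-2(d+k)-2}\Bigl(R^{(k-1)/3+(4k+1)\e}\X(U)+R^{-N}\Bigr)^{1/2}+R^{-\e/3}\norm{T}.\]
The last term is absorbed on the left. So in all cases
\[\norm{T}^2\lesssim R^{C_0\e}\bigl(R^{(k-1)/3}\X(U)+R^{-N}\bigr),\]
with $C_0$ depending only on $d$. By (\ref{eq_taylor}) the same bound holds for $E:L^2(Q')\to L^2(U)$. As $Q$ is a union of $O(R^{k\e})$ such cubes $Q'$, it holds for $E:L^2(Q)\to L^2(U)$ with a larger $C_0$.

Finally, the set on which $w\le R^{-N-d}$ contributes $O(R^{-N})\norm{f}_2^2$ to $\int\abs{Ef}^2w$. The rest is a union of $O(\log R)$ tame sets $U_t=\{t<w\le2t\}$, and $t\X(U_t)\le\X(w)$. Summing over $t$ and renaming $\e$ completes the proof.
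\end{proof}

\begin{remark}
For $k=1$ the theorem is the local Mizohata--Takeuchi inequality for semialgebraic weights of bounded complexity, on an arbitrary smooth curve in $\R^d$. By \cite{CGKOZZ}, it is false for general weights already when $d=2$.
\end{remark}

\section{Sharpness of the exponent}

Let $k\ge2$ and $d=\binom{k+3}{3}-1$, and let the components of $\g$ be the monomials in $s_1,\dots,s_k$ of degrees $1$, $2$ and $3$. For $k=2$ this is a surface in $\R^9$.

\begin{theorem}\label{theorem_sharp}
For all large $R$ there is a semialgebraic set $U\subseteq B_R$, of complexity depending only on $k$, such that
\[\X(U)\lesssim R^{2k/3},\qquad\int_U\abs{E1}^2\gtrsim R^{2k/3}\,R^{(k-1)/3}.\]
Hence the exponent $(k-1)/3$ in theorem \ref{theorem_main} cannot be reduced.
\end{theorem}

Identify $x\in\R^d$ with the polynomial $x(s)=x\cdot\g(s)$. Then $\R^d$ is the space of polynomials of degree at most $3$ modulo constants, and the translates of $N_s$ are the planes
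\[\Pi_{s,v}=\{x:\nabla x(s)=v\},\qquad v\in\R^k.\]
Write $s=(s',s_k)$, put $\eta=1/(6d)$, and let $\lambda$ be large. We take $U$ to be the set of polynomials
\[x=\tfrac13\lambda^3l^3+c\lambda l+p,\qquad l(s)=s_k-a\cdot s'-b,\]
where
\[a\in(0,\eta)^{k-1},\qquad b\in(\tfrac13,\tfrac12),\qquad c\in(1,2),\]
and where $p$ has all its coefficients in $(-\eta,\eta)$ and contains none of the monomials $1$, $s_k$, $s_k^2$, $s_k^2s_i$ ($i<k$).

The coefficients of $s_k^2s_i$, $s_k^2$ and $s_k$ in $x$ are $-\lambda^3a_i$, $-\lambda^3b$ and $\lambda^3b^2+c\lambda$. So the map $(a,b,c,p)\mapsto x$ is injective, with Jacobian of absolute value $\lambda^{3k+1}$, and
\begin{equation}\label{eq_volume}
\abs{U}\gtrsim\lambda^{3k+1}.
\end{equation}
The set $U$ is tame. It lies in $B_R$ if $\lambda$ is a small constant multiple of $R^{1/3}$, which we now assume.

\begin{lemma}\label{lemma_sections}
$\X(U)\lesssim\lambda^{2k}$.
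\end{lemma}
\begin{proof}
Fix $s\in Q$ and $v=(v',v_k)$. The plane $\Pi_{s,v}$ is a graph of bounded slope over the space of coefficients of degrees $2$ and $3$. For $x\in U$ these coefficients are parametrised by $a$, $b$ and the non-linear part of $p$, with Jacobian of absolute value $\lambda^{3k}$. It is therefore enough to show that the pairs $(a,b)$ arising from points of $U\cap\Pi_{s,v}$ form a set of measure $O(\lambda^{-k})$.

Put $y=\lambda l(s)$. For such a point,
\[v=\nabla x(s)=\lambda(y^2+c)\,(-a,1)+O(1).\]
Since $y^2+c\ge1$, we have $v_k\gtrsim\lambda$, and hence $a=-v'/v_k+O(\lambda^{-1})$. Moreover $y^2=v_k/\lambda+O(1)$, which confines $y$ to a set of measure $O(1)$. For each $a$, this confines $b$ to a set of measure $O(\lambda^{-1})$.
\end{proof}

\begin{lemma}\label{lemma_Airy}
$\abs{E1(x)}\gtrsim\lambda^{-1}$ for all $x\in U$.
\end{lemma}
\begin{proof}
Fix $s'$, put $s_*=a\cdot s'+b\in[\frac13,\frac23]$, and substitute $s_k=s_*+y/\lambda$. Apart from a unimodular factor depending only on $x$, the integral of $e^{ix(s)}$ over $s_k$ is
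\[\frac1\lambda\int_{-\lambda s_*}^{\lambda(1-s_*)}e^{i(y^3/3+cy)}\,e^{ip(s',s_*+y/\lambda)}\,dy.\]
The second exponential has total variation $O(1)$. Let $Y=\lambda^{1/4}$. One integration by parts shows that the range $\abs{y}>Y$ contributes $O(Y^{-2})$ to the last integral. On $\abs{y}\le Y$, replacing the second exponential by its value at $y=0$ changes the integral by $O(Y^2/\lambda)$. The expression is therefore equal to
\[\frac1\lambda\Bigl(2\pi\,\mathrm{Ai}(c)\,e^{ip(s',s_*)}+O(\lambda^{-1/2})\Bigr).\]
The Airy function $\mathrm{Ai}$ is positive on $[1,2]$. Also $\abs{p}\le1/6$ on $Q$, so that $\mathrm{Re}\,e^{ip}\ge1/2$. Taking real parts and integrating over $s'$ proves the lemma.
\end{proof}

By (\ref{eq_volume}) and lemma \ref{lemma_Airy}, $\int_U\abs{E1}^2\gtrsim\lambda^{3k-1}$. Together with lemma \ref{lemma_sections}, this proves theorem \ref{theorem_sharp}.

\begin{remark}
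No polynomial in $U$ has a critical point in $Q$, so $U$ does not meet any of the spaces $N_s$. In the language of geometrical optics, $U$ lies on the dark side of a caustic of $E1$. It is close enough to the caustic for the wave to be of full size there, and the normal planes do not detect this.
\end{remark}

\section{Related problems}

\subsection{Small codimension}
Theorems \ref{theorem_main} and \ref{theorem_sharp} determine the worst exponent for each $k$, but not for each pair $(k,d)$.

A power loss occurs in codimension $7$ for every $k\ge2$. Indeed, take the components of $\g$ to be $s_3,\dots,s_k$ together with the nine monomials of degrees $1$, $2$, $3$ in $s_1,s_2$. If $U\subseteq\R^9$ is the set constructed above for $k=2$, then $U\times[-1,1]^{k-2}$ gives a loss of $R^{1/3}$. Our example says nothing about smaller codimension. In particular, we do not claim that theorem \ref{theorem_main} is sharp for hypersurfaces of dimension at least $2$.

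\subsection{The global inequality for curves}
For uniformly convex plane curves and characteristic functions, the result of \cite{HWZ} has no factor $R^\e$. Our argument loses such a factor at several points, most seriously in proposition \ref{prop_testing}, where the complexity of the chirps grows as $\eta$ decreases. We do not know whether the factor can be removed for the moment curve in $\R^3$.

\end{document}
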